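\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newcommand\Defn[1]{\textbf{#1}}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\Hyp{\mathbb{H}}
\newcommand\E{\mathbb{E}}
\newcommand\Reg{\mathcal{R}}
\newcommand\inner[1]{\langle {#1} \rangle}
\newcommand\defeq{\coloneqq}
\DeclareMathOperator{\cut}{cut}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\title{Angle sums and the dimension of hyperbolic Coxeter polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
    Hyperbolic Coxeter polytopes are the fundamental domains of discrete
    reflection groups in hyperbolic space. Vinberg (1984) showed that compact
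    ones have dimension at most $29$. Prokhorov and Khovanskii (1986) showed
    that those of finite volume have dimension at most $995$. We lower the
    second bound to $95$. The proof writes the sum of the planar angles at a
    vertex as an average over the regions of a hyperplane arrangement and
    estimates each term by the $h$-vector of the vertex figure. The estimate is
    strongest at those cusps where the Coxeter diagram gives the least
    information, which allows us to work with two-dimensional faces only.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A convex polytope $P$ in hyperbolic space $\Hyp^n$ is a \Defn{Coxeter polytope}
if each of its dihedral angles is of the form $\pi/m$ for an integer $m \geq 2$.
The reflections in its facets generate a discrete group with fundamental domain
$P$. Spherical and Euclidean Coxeter polytopes exist in every dimension. In
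hyperbolic space this is not so:

\begin{thm}[Vinberg~\cite{Vinberg84}, Prokhorov~\cite{Prokhorov},
    Khovanskii~\cite{Khovanskii}]\label{thm:old}
    Let $P \subseteq \Hyp^n$ be a Coxeter polytope.
    \begin{enumerate}
    \item If $P$ is compact, then $n \leq 29$.
    \item If $P$ has finite volume, then $n \leq 995$.
    \end{enumerate}
\end{thm}

Examples of finite volume are known for $n \leq 19$, see~\cite{Vinberg85}, and
for $n = 21$ by work of Borcherds~\cite{Borcherds}. It is a long-standing
problem to close the gap between $21$ and $995$. Much better bounds are available
for special classes, for instance $n \leq 12$ for right-angled
polytopes~\cite{Dufour}, but to our knowledge the general bound has not been
lowered since 1986. In this paper we show:

\begin{thm}\label{thm:main}
    Let $P \subseteq \Hyp^n$ be a Coxeter polytope of finite volume. Then
    $n \leq 95$.
\end{thm}

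This does not determine the largest dimension that occurs, which remains open.
No assumption on arithmeticity, on the dihedral angles or on the cusps is made,
and the proof needs no computer.

We briefly compare with the earlier proofs. By an inequality of
Nikulin~\cite{Nikulin}, a simple polytope of large dimension has many triangles
or quadrilaterals among its $2$-faces. Vinberg showed that each such face has a
corner whose two sides are near each other in the Coxeter diagram, and that there
are too few corners of this kind. A polytope of finite volume need not be simple
at its cusps, and there \emph{every} corner may be of this kind. Khovanskii
extended Nikulin's inequality to polytopes that are simple at their edges, and
Prokhorov ran the counting argument with $3$-faces in place of $2$-faces. This
detour accounts for most of the difference between the two bounds in
Theorem~\ref{thm:old}.

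We return to $2$-faces by way of angle sums. Perles and Shephard~\cite{PS67}
expressed angle sums as averages over projections. Manecke~\cite{Manecke} put
this in the following form: an angle sum is a weighted sum over the regions of a
hyperplane arrangement, each region splits the polytope into a dark and a bright
side, and inequalities for the $h$-vectors of the two sides carry over to the
angle sum. We apply his method to a single vertex. Angles are normalized so that
a full turn is $1$.

\begin{thm}\label{thm:angles}
    Let $C \subseteq \R^{D+1}$ be a cone over a simple $D$-polytope $Q$, and let
    $\theta(C)$ be the sum of the angles of the two-dimensional faces of $C$.
    Then
    \[
        \theta(C) \ \leq \ \frac12 \sum_{j=0}^D \Big| j - \frac D2 \Big| \,
        h_j(Q)\,.
    \]
    If $Q$ is combinatorially a product of simplices with $m_1, \dots, m_r$
    vertices, then
    \[
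        \theta(C) \ \leq \ \frac{m_1 \cdots m_r}{8}
        \sqrt{m_1^2 + \dots + m_r^2}\,.
    \]
\end{thm}

The count behind the first inequality goes back to Khovanskii~\cite{Khovanskii}.
Estimated uniformly over all simple polytopes, it says that the average angle is
at most about $\frac14$. Our point is to keep the dependence on $Q$. The vertex
figure of a cusp is a product of simplices, with one factor for each component of
its diagram. If the components are large, then few pairs of nodes are near each
other. If they are small, then the average angle is far below $\frac14$, and we
can afford that all pairs are near each other. The scheme of weighting corners is
Vinberg's, and the use of indefinite diagrams with at most ten nodes follows
Prokhorov.

Section~\ref{sec:diagrams} collects the facts on Coxeter diagrams that we need,
and Theorem~\ref{thm:angles} is proved in Section~\ref{sec:angles}. In
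Section~\ref{sec:polygons} we define close corners, bound their number and find
them in every triangle and quadrilateral. The two parts are put together in
Section~\ref{sec:bound}.

\section{Coxeter diagrams}\label{sec:diagrams}
Throughout, $P \subseteq \Hyp^n$ is a Coxeter polytope of finite volume and
$n \geq 3$. We view $\Hyp^n$ inside the Lorentzian space $\R^{n,1}$ and write
$e_x$ for the outer unit normal of a facet $x$. In the Klein model the closure of
$P$ is a Euclidean polytope, which we also call $P$. Its points are the rays of
the cone $\{u : \inner{u, e_x} \leq 0 \text{ for all } x\}$. A vertex is either
\Defn{finite} or lies on the sphere at infinity, in which case it is a
\Defn{cusp}.

For distinct facets, $\inner{e_x, e_y}$ equals $-\cos(\pi/m)$ if they meet at the
angle $\pi/m$, and it is at most $-1$ if they do not meet in $\Hyp^n$. The
\Defn{Coxeter diagram} of $P$ has the facets as its nodes, and $x$ and $y$ are
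adjacent if $\inner{e_x, e_y} \neq 0$. In that case
$\inner{e_x, e_y} \leq -\frac12$, and the edge is \Defn{simple} if equality
holds. Every set of nodes is identified with the subdiagram that it induces. A
subdiagram is \Defn{elliptic} if its Gram matrix is positive definite, and
\Defn{indefinite} if this matrix has a negative eigenvalue. We call it
\Defn{parabolic} if it is connected and its Gram matrix is positive semidefinite
and singular.

Two more terms will be convenient. A \Defn{tail} attached at a node $p$ is a
sequence of nodes $q_1, \dots, q_s$ such that $p, q_1, \dots, q_s$ is a path of
simple edges and no further edge contains one of the $q_i$. A \Defn{string} is a
path of simple edges in which each of the two ends may be modified in one of two
ways: either the last edge is made non-simple, or a second leaf is attached by a
simple edge to the neighbor of the last node. In the second case the end is a
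\Defn{fork}.

The following facts are part of the classification of finite, affine and
hyperbolic Coxeter groups, see \cite[\S\S2.4--2.7, 6.8--6.9]{Humphreys}.

\begin{prop}\label{prop:classification}\leavevmode
    \begin{enumerate}
    \item Elliptic diagrams are forests, and a parabolic diagram is a tree or a
        cycle. A connected elliptic or parabolic diagram with at least ten nodes
        is a string or a cycle of simple edges.
    \item The kernel of the Gram matrix of a parabolic diagram is spanned by a
        vector with positive entries. The only parabolic diagrams with a tail of
        at least three nodes are $\widetilde E_7$ and $\widetilde E_8$.
    \item An inclusion-minimal non-elliptic diagram is connected. It is
        parabolic, or it is indefinite and has at most five nodes.
    \item An inclusion-minimal indefinite diagram is connected and has at most
        ten nodes.
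    \end{enumerate}
\end{prop}

The diagrams $\widetilde E_6$, $\widetilde E_7$ and $\widetilde E_8$ are trees of
simple edges with one branch node, whose three arms have $(2,2,2)$, $(1,3,3)$ and
$(1,2,5)$ nodes, respectively. The diagram $\widetilde D_5$ consists of two
adjacent nodes, each of which carries two leaves. A diagram that contains one of
these four as a subgraph, induced or not, is not elliptic, as one sees by
evaluating its quadratic form at the positive kernel vector.

The faces of $P$ can be read off from the diagram:

\begin{prop}[{\cite[Theorems~3.1 and~3.2]{Vinberg85}}]\label{prop:faces}
    Sending a face to the set of facets containing it is a bijection between the
    faces of codimension $k$ that meet $\Hyp^n$ and the elliptic subdiagrams with
    $k$ nodes. The facets containing a cusp form a diagram whose components
    $K_1, \dots, K_r$ are parabolic and satisfy $\sum_i (|K_i| - 1) = n - 1$. The
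    vertex figure of the cusp is combinatorially a product of $r$ simplices, and
    the facets of the $i$-th simplex correspond to the nodes of $K_i$.
\end{prop}

Let $F$ be a $2$-face of $P$, and let $J$ be the set of the $n-2$ facets
containing it. Every edge of $F$ lies in exactly one further facet $x$, which we
call a \Defn{side} of $F$. The diagram $J \cup \{x\}$ is elliptic. A
\Defn{corner} is a pair $(v, F)$ where $v$ is a vertex of the $2$-face $F$. If
$x$ and $y$ are the two sides at $v$, then the \Defn{diagram of the corner} is
$J \cup \{x, y\}$.

At a finite vertex $v$, the corners correspond to the pairs among the $n$ facets
containing $v$. At a cusp they correspond to the edges of a product of simplices.
That is, one chooses an index $i$, a pair $\{x, y\} \subseteq K_i$ of sides, and
one node to be left out of each of the other components. The component of
$J \cup \{x, y\}$ containing $x$ is then $K_i$. In both cases, every component of
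the diagram of a corner is elliptic or parabolic.

\begin{lem}\label{lem:indefinite}
    If $F$ is a triangle with sides $x, y, z$, then $J \cup \{x, y, z\}$ is
    indefinite. If $F$ is a quadrilateral and $x, z$ are opposite sides, then
    $J \cup \{x, z\}$ is indefinite.
\end{lem}
\begin{proof}
    In the first case the $n+1$ normals are linearly independent, so they span
    $\R^{n,1}$.

    In the second case, no point of $P$ lies on all the facets in
    $J \cup \{x, z\}$. By Proposition~\ref{prop:faces}, this diagram is not
    elliptic. If it were not indefinite, it would have a parabolic component $M$.
    Let $u = \sum_{p \in M} c_p e_p$, where $c$ is the positive kernel vector.
    Then $u \neq 0$, because $u$ has a negative product with any interior point of
    $P$. Moreover $\inner{u, e_q} \leq 0$ for all facets $q$, with equality for
    $q \in J \cup \{x, z\}$. So $u$ is a point of $P$ on all of these facets, a
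    contradiction.
\end{proof}

\section{Angle sums of cones}\label{sec:angles}
This section is purely Euclidean. Let $Q$ be a simple $D$-polytope that lies in a
hyperplane of $\R^{D+1}$ missing the origin, and let $C$ be the cone over $Q$.
The two-dimensional faces of $C$ are the cones over the edges of $Q$.

Consider the arrangement of the hyperplanes $q^\perp$, where $q$ runs through the
vertices of $Q$, and let $\Reg$ be the set of its regions. For $R \in \Reg$ let
$\nu(R)$ be the solid angle of $R$, so that $\sum_R \nu(R) = 1$. Pick $\xi$ in the
interior of $R$. We call a vertex $q$ \Defn{dark} if $\inner{\xi, q} < 0$, and
\Defn{bright} otherwise. This depends only on $R$. Let $\cut(R)$ be the number of
edges of $Q$ with one dark and one bright endpoint. A uniformly random linear
hyperplane separates two vectors with probability equal to twice their angle.
Summing over all edges gives
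\begin{equation}\label{eq:regions}
    \theta(C) \ = \ \frac12 \sum_{R \in \Reg} \nu(R) \cdot \cut(R)\,.
\end{equation}

Now choose $\xi \in R$ so that it takes distinct values on the vertices of $Q$.
The \Defn{index} of a vertex is the number of its neighbors with a smaller value.
The number $h_j(Q)$ of vertices of index $j$ does not depend on $\xi$. The vector
$(h_0(Q), \dots, h_D(Q))$ is the \Defn{$h$-vector} of $Q$, and it satisfies
$h_j(Q) = h_{D-j}(Q)$, see \cite[Chapter~8]{Ziegler}. Let $h_j(R)$ be the number
of dark vertices of index $j$. In polar terms, the dark vertices form an initial
segment of a line shelling, and $h(R)$ is the $h$-vector of that segment, as
in~\cite{Manecke}. Clearly $0 \leq h_j(R) \leq h_j(Q)$.

\begin{lem}\label{lem:cut}
    For every region $R \in \Reg$,
    \[
        \cut(R) \ = \ \sum_{j=0}^D (D - 2j) \, h_j(R) \ \leq \
        \sum_{j=0}^D \Big| j - \frac D2 \Big| \, h_j(Q)\,.
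    \]
\end{lem}
\begin{proof}
    At a vertex of index $j$, the number of edges going up minus the number of
    edges going down is $D - 2j$. Add this over all dark vertices. An edge with two
    dark endpoints contributes $1 - 1 = 0$, and an edge with one dark endpoint
    contributes $1$. This is the equality. The sum is at most
    $\sum_{j < D/2} (D - 2j) h_j(Q)$, which equals the right hand side by the
    symmetry of the $h$-vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:angles}]
    The first inequality follows from \eqref{eq:regions} and
    Lemma~\ref{lem:cut}. For a product of simplices we have
    \[
        \sum_{j=0}^D h_j(Q) \, t^j \ = \
        \prod_{i=1}^r \big(1 + t + \dots + t^{m_i - 1}\big)\,.
    \]
    So the first inequality reads
    $\theta(C) \leq \frac12 m_1 \cdots m_r \cdot \E|X|$, where
    $X = X_1 + \dots + X_r - \frac D2$ and the $X_i$ are independent and uniform
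    on $\{0, \dots, m_i - 1\}$.

    To bound $\E|X|$ we use a classical argument for unimodal distributions. Let
    $Y = X + U$, where $U$ is independent of $X$ and uniform on
    $[-\frac12, \frac12]$. A product of polynomials with non-negative, symmetric
    and unimodal coefficients has the same three properties. Hence the density of
    $Y$ is even and non-increasing on $[0, \infty)$, and $Y$ is a mixture of
    uniform distributions on intervals $[-T, T]$. It follows that
    $\E|Y| = \frac12 \E T$ and $\E Y^2 = \frac13 \E T^2$. On the other hand,
    $12 \, \E Y^2 = 1 + \sum_i (m_i^2 - 1) \leq \sum_i m_i^2$. By Jensen's
    inequality,
    \[
        \E|X| \ \leq \ \E|Y| \ \leq \ \tfrac12 \sqrt{3 \, \E Y^2} \ \leq \
        \tfrac14 \sqrt{m_1^2 + \dots + m_r^2}\,. \qedhere
    \]
\end{proof}

\begin{example}
    Let $Q$ be a combinatorial $6$-cube. It has $192$ edges, and the first
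    inequality gives $\theta(C) \leq 30$. The average angle is therefore at most
    $\frac{5}{32}$. The average angle of a polygon is at least $\frac16$, so no
    $7$-polytope has only cubes as vertex figures. This is dual to a theorem of
    Perles and Shephard on cross-polytopes~\cite{PS67b}. It also recovers the
    fact that there is no ideal right-angled polytope in $\Hyp^7$,
    see~\cite{Kolpakov}.
\end{example}

\section{Triangles and quadrilaterals}\label{sec:polygons}
We now single out the corners that triangles and quadrilaterals are forced to
have. Define a non-increasing function $\rho$ by
\[
    \rho(0) \defeq 6\,, \qquad \rho(1) \defeq \rho(2) \defeq 5\,, \qquad
    \rho(3) \defeq 4\,, \qquad \rho(e) \defeq 3 \quad \text{for } e \geq 4\,.
\]
Let $K$ be a connected elliptic or parabolic diagram, and let $x, y \in K$ be two
nodes at distance $\delta \geq 1$. If $K$ is a cycle, then $\{x, y\}$ is
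\Defn{close} if $\delta \leq 8$. If $K$ is a tree, let
$x = p_0, p_1, \dots, p_\delta = y$ be the path between them. The \Defn{depth} $e$
of $x$ is the length of a longest path that starts at $x$ and avoids $p_1$. The
depth $e'$ of $y$ is defined in the same way with $p_{\delta-1}$. In this case
$\{x, y\}$ is \Defn{close} if
\[
    \delta \ \leq \ \rho(e) + \rho(e') + 2\,.
\]
Pairs at distance at most $8$ are always close. A corner is \Defn{close} if its
two sides lie in the same component of its diagram and are close in that
component.

\begin{lem}\label{lem:count}
    A connected elliptic or parabolic diagram $K$ with $N$ nodes has at most $8N$
    close pairs.
\end{lem}
\begin{proof}
    For $N \leq 17$ there are at most $8N$ pairs altogether. Let $N \geq 18$. A
    cycle has exactly $8N$ close pairs, so we may assume that $K$ is a string.
    List its nodes from left to right, with the two leaves of a fork next to each
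    other. Let $f = 1$ if the left end is a fork and $f = 0$ otherwise, and define
    $f'$ likewise for the right end. Put $\varphi(i) \defeq 5$ for $i \leq 3$ and
    $\varphi(i) \defeq \max(i, 6)$ for $i \geq 4$.

    Suppose that $\varphi(i) + \varphi(j) \leq N - 8$. Let $x$ be the $i$-th node
    from the left and $y$ the $j$-th node from the right. Then $x$ lies to the
    left of $y$ and has depth $e = \max(i - 1 - f, 0)$. The values of
    $e + \rho(e)$ for $e = 0, 1, 2, \dots$ are $6, 6, 7, 7, 7, 8, 9, \dots$, so
    \[
        e + \rho(e) + f \ \leq \ \varphi(i) + 2\,.
    \]
    The same holds for $y$. Since $N = \delta + 1 + e + e' + f + f'$, we obtain
    \[
        \delta - \rho(e) - \rho(e') \ \geq \ N - 5 - \varphi(i) - \varphi(j)
        \ \geq \ 3\,,
    \]
    and $\{x, y\}$ is not close.

    It remains to count these pairs $(i, j)$. The function $\varphi - 5$ takes the
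    values $0$ and $1$ three times each, and every larger integer once. With
    $T \defeq N - 18$, the number of pairs is therefore at least
    \[
        \binom{T+2}{2} + 2 \big( 2(T+1) + 2T \big) + 4 \ = \
        \frac{(T+1)(T+18)}{2} \ = \ \binom N2 - 8N\,. \qedhere
    \]
\end{proof}

\begin{prop}\label{prop:triangle}
    Every triangle of $P$ has at least two close corners.
\end{prop}
\begin{proof}
    Let $x, y, z$ be the sides. By Lemma~\ref{lem:indefinite} there is a minimal
    indefinite diagram $L \subseteq J \cup \{x, y, z\}$. The diagram of a corner is
    not indefinite, so $L$ contains all three sides. By
    Proposition~\ref{prop:classification}(4), $L$ is connected and has at most ten
    nodes. Because it is connected, at least two of the three pairs of sides are
    joined by a path in $L$ that avoids the third side. Such a path lies in the
    diagram of the corresponding corner and has length at most $8$.
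\end{proof}

Quadrilaterals take more work.

\begin{prop}\label{prop:quadrilateral}
    Every quadrilateral of $P$ has a close corner.
\end{prop}
\begin{proof}
    Let $x, y, z, w$ be the sides in cyclic order, and assume that no corner is
    close. Then:
    \begin{equation}\label{eq:far}
        \text{every path from $\{x, z\}$ to $\{y, w\}$ with inner nodes in $J$ has
          length at least $9$.}
    \end{equation}
    By Lemma~\ref{lem:indefinite}, we can choose non-elliptic diagrams
    $M \subseteq J \cup \{x, z\}$ and $M' \subseteq J \cup \{y, w\}$, each with the
    least possible number of nodes. Both are connected. As $J$ together with a
    single side is elliptic, we have $x, z \in M$ and $y, w \in M'$.

    \smallskip
    \emph{Step 1: The diagram $M \cup M'$ is connected, or it becomes connected
      after adding one node $q \in J$.}
    Suppose that $M$ and $M'$ are disjoint and that no edge joins them. Then the
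    normals of $M$ and of $M'$ span orthogonal subspaces. The first subspace
    contains a vector $u \neq 0$ with $\inner{u, u} \leq 0$. If $M$ is indefinite,
    we take $\inner{u, u} < 0$, and if $M$ is parabolic, we take the vector from
    the proof of Lemma~\ref{lem:indefinite}. Choose $u'$ in the same way for $M'$.
    In $\R^{n,1}$, two such vectors can be orthogonal only if they are isotropic
    and proportional. Hence $M$ is parabolic, and $u$ is orthogonal to the normals
    of $M$.

    The normals of $J \cup \{x, z\}$ span a vector of negative square, and such a
    vector is not orthogonal to $u$. So $\inner{e_q, u} \neq 0$ for some
    $q \in J \setminus M$. Then also $\inner{e_q, u'} \neq 0$, and $q$ is adjacent
    to both $M$ and $M'$.

    \smallskip
    \emph{Step 2: A connecting path.}
    In the connected diagram from Step~1, take a shortest path
    $p_0, \dots, p_\delta$ from $\{x, z\}$ to $\{y, w\}$, say with $p_0 = x$ and
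    $p_\delta = y$. Its inner nodes lie in $J$, and $\delta \geq 9$. Let $K$ be the
    component of $J \cup \{x, y\}$ that contains the path. It has at least ten
    nodes, so it is a string or a cycle. Consequently, each of
    $p_2, \dots, p_{\delta-2}$ lies on exactly two edges of $K$, and these are
    simple. The only possible neighbor of $p_{\delta-1}$ in $K$ outside the path is
    the second leaf $y'$ of a fork.

    The node $z$ is not adjacent to any $p_i$ with $i \geq 2$, since the path is
    shortest, and it is not adjacent to $y'$ by \eqref{eq:far}. Therefore the
    nodes $p_2, \dots, p_{\delta-1}$, followed by $y'$ if it exists, form a tail of
    the diagram $J \cup \{x, z\}$, attached at $p_1$. As $M$ is connected and
    contains $x$, the inner nodes of the path that lie in $M$ are
    $p_1, \dots, p_t$ for some $t \geq 0$. In the same way, $M'$ contains exactly
    the last $t'$ inner nodes for some $t' \geq 0$. At most one inner node lies in
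    neither, so
    \begin{equation}\label{eq:length}
        \delta \ \leq \ t + t' + 2\,.
    \end{equation}

    \emph{Step 3: Bounding $t$.}
    Let $e$ be the length of a longest path in the forest $J \cup \{x\}$ that
    starts at $x$ and avoids $p_1$. We claim that $t \leq \rho(e)$, possibly after
    exchanging the names of $x$ and $z$ when both are adjacent to $p_1$.

    We may assume $t \geq 4$. Then $M$ contains the six nodes
    $x, z, p_1, \dots, p_4$ and has a tail with at least three nodes. By
    Proposition~\ref{prop:classification}(2) and~(3), $M$ is $\widetilde E_7$ or
    $\widetilde E_8$. The tail has at most five nodes. Since $\delta \geq 9$, it
    consists of $p_2, \dots, p_t$, and $p_t$ is a leaf of $M$. Let $b$ be the
    branch node of $M$. There are three cases. In each of them we use that no
    non-elliptic subdiagram of $J \cup \{x, z\}$ has fewer nodes than $M$.

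    \emph{Case 1: $b = p_1$.} Here $t = 4$ or $t = 6$, and it suffices to show
    $e = 0$. The neighbors of $p_1$ in $M$ are $p_2$, $x$ and a third node $c$. If
    $c \in J$, then $x$ and $c$ are the two leaves of a fork of $K$, and $e = 0$.
    Otherwise $c = z$, and the path that starts at $z$ instead of $x$ is also
    shortest. We choose the names so that $x$ is the arm of $M$ with one node. Then
    $z$ has a neighbor $z_1 \neq p_1$ in $M$. If $x$ had a neighbor
    $x_1 \neq p_1$ in $J$, then $x_1 \notin M$, and the arms $(x, x_1)$,
    $(z, z_1)$ and $(p_2, p_3)$ at $p_1$ would form a subgraph $\widetilde E_6$.
    This has fewer nodes than $M$, so $e = 0$.

    \emph{Case 2: $b = x$.} Here $M$ is $\widetilde E_8$ and $t = 5$, and we need
    $e \leq 2$. Suppose that $x, x_1, x_2, x_3$ is a path in $J \cup \{x\}$
    avoiding $p_1$. The node $x$ has a neighbor $c$ in $M$ other than $p_1$ and
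    $x_1$. Since $J \cup \{x\}$ is a forest, the arms $(c)$, $(x_1, x_2, x_3)$ and
    $(p_1, p_2, p_3)$ at $x$ are disjoint. They form a subgraph $\widetilde E_7$,
    which has fewer nodes than $M$.

    \emph{Case 3: $b \notin \{p_1, x\}$.} Here $M$ is $\widetilde E_8$, $t = 4$,
    and the neighbors of $x$ in $M$ are $p_1$ and $b$. We need $e \leq 3$. If $x$
    had a neighbor in $J$ other than $p_1$ and $b$, then $x$ and $b$ would be the
    two branch nodes of a subgraph $\widetilde D_5$. So if $e \geq 4$, then there
    is a path $x, b, x_2, x_3, x_4$ in $J \cup \{x\}$. The node $b$ has a neighbor
    $c$ in $M$ other than $x$ and $x_2$. The arms $(c)$, $(x_2, x_3, x_4)$ and
    $(x, p_1, p_2)$ at $b$ form a subgraph $\widetilde E_7$. Both subgraphs have
    fewer nodes than $M$. This proves the claim.

    \smallskip
    \emph{Step 4: Conclusion.}
    The same argument at the other end gives $t' \leq \rho(e')$, possibly after
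    exchanging $y$ and $w$. An exchange at one end does not change the numbers
    $t$ and $e$, or $t'$ and $e'$, at the other end. With the final choice of
    names, \eqref{eq:length} yields $\delta \leq \rho(e) + \rho(e') + 2$. If $K$ is
    a string, then $e$ and $e'$ are the depths of $x$ and $y$, so the corner with
    sides $x$ and $y$ is close. If $K$ is a cycle, then its second arc from $x$ to
    $y$ has length at least $9$ by \eqref{eq:far}. Thus $e, e' \geq 4$ and
    $\delta \leq 8$. In both cases we have reached a contradiction.
\end{proof}

The dependence on the depths cannot be dropped from the definition of close
pairs:

\begin{example}
    The reflection group of the even unimodular lattice of signature $(17, 1)$ has
    a Coxeter polytope with $19$ facets, see \cite[Chapter~27]{ConwaySloane}. Its
    diagram is a path with $17$ nodes, with a leaf $z$ attached to the third node
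    $x$ and a leaf $w$ attached to the fifteenth node $y$. The other $15$ nodes
    define a quadrilateral with sides $x, y, z, w$. In three of its corners the two
    sides lie in different components. In the fourth, $\delta = 12$ and
    $e = e' = 2$, so that $\delta = \rho(e) + \rho(e') + 2$.
\end{example}

\section{The dimension bound}\label{sec:bound}
We compare two weights on the corners of $P$. The first is the Euclidean
\Defn{exterior angle} $\eps(v, F)$ in the Klein model, that is, $\frac12$ minus
the angle of $F$ at $v$. For every $2$-face,
\begin{equation}\label{eq:exterior}
    \sum_{v \in F} \eps(v, F) \ = \ 1\,.
\end{equation}
The second depends only on the Coxeter diagram. With $a \defeq \frac{12}{55}$ and
$b \defeq \frac{43}{110}$, let
\[
    \alpha(v, F) \ \defeq \
    \begin{cases}
        b & \text{if $(v, F)$ is close}\,,\\
        a & \text{otherwise}\,.
    \end{cases}
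\]

\begin{lem}\label{lem:polygon}
    Every $2$-face $F$ of $P$ satisfies $\sum_{v \in F} \alpha(v, F) \geq 1$.
\end{lem}
\begin{proof}
    We have $b > a$ and $5a > 1$, which settles polygons with at least five
    vertices. For quadrilaterals use Proposition~\ref{prop:quadrilateral} and
    $3a + b > 1$. For triangles use Proposition~\ref{prop:triangle} and
    $a + 2b = 1$.
\end{proof}

At the vertices the inequality goes the other way.

\begin{prop}\label{prop:vertex}
    If $n \geq 96$, then every vertex $v$ of $P$ satisfies
    \[
        \sum_{F \ni v} \alpha(v, F) \ < \ \sum_{F \ni v} \eps(v, F)\,,
    \]
    where the sums are over the $2$-faces containing $v$.
\end{prop}
\begin{proof}
    Let $D \defeq n - 1 \geq 95$. If $v$ is a cusp, let $K_1, \dots, K_r$ be the
    components of its diagram. If $v$ is finite, let $r = 1$ and let $K_1$ be the
    set of all $n$ facets containing $v$. Put $m_i \defeq |K_i|$,
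    $d_i \defeq m_i - 1$ and $V \defeq m_1 \cdots m_r$. In both cases the vertex
    figure is a product of simplices of dimensions $d_1, \dots, d_r$, and
    $\sum_i d_i = D$. There are $VD/2$ corners at $v$, so
    Theorem~\ref{thm:angles} gives
    \[
        \sum_{F \ni v} \eps(v, F) \ \geq \
        \frac V8 \Big( 2D - \sqrt{m_1^2 + \dots + m_r^2} \Big)\,.
    \]

    Each of the $m_i d_i / 2$ pairs in $K_i$ is the pair of sides of exactly
    $V / m_i$ corners. By Lemma~\ref{lem:count}, applied to the components of
    $K_i$, at most $m_i \min(d_i, 16) / 2$ of these pairs are close. Hence
    \[
        \sum_{F \ni v} \alpha(v, F) \ \leq \
        \frac V2 \sum_{i=1}^r \big( a \, d_i + (b - a) \min(d_i, 16) \big)\,.
    \]
    Set
    \[
        s(d) \ \defeq \ (2 - 4a) \, d - 4 (b - a) \min(d, 16) \ = \
        \frac{62 \, d - 38 \min(d, 16)}{55}
    \]
    and $S \defeq \sum_i s(d_i)$. By the two estimates above, it is enough to prove
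    $S^2 > \sum_i m_i^2$. As $S^2 = \sum_i S \cdot s(d_i)$, this follows if
    $S > m_i^2 / s(d_i)$ for every $i$. Now $s(d) \geq \frac{24}{55} d$ for all
    $d$, and so $S \geq s(d_i) + \frac{24}{55} (D - d_i)$. We are left to show
    that
    \[
        g(d) \ \defeq \ s(d) + \frac{24}{55} (D - d) - \frac{(d+1)^2}{s(d)}
    \]
    is positive for $1 \leq d \leq D$.

    For $d \leq 16$ we have $s(d) = \frac{24}{55} d$, and $(d+1)^2/d$ is
    increasing. Therefore
    \[
        g(d) \ \geq \ \frac{24 \cdot 95}{55} - \frac{55 \cdot 289}{24 \cdot 16}
        \ = \ \frac{875520 - 874225}{55 \cdot 384} \ > \ 0\,.
    \]
    On the interval $[16, D]$, the function $s$ is affine and positive. Thus
    $(d+1)^2 / s(d)$ is convex there and $g$ is concave, so it suffices to check
    the endpoints. We have just seen that $g(16) > 0$. Finally, $g(D) > 0$ means
    $s(D) > D + 1$, that is, $7D > 663$. This holds for $D \geq 95$.
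\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Suppose that $n \geq 96$, and let $f_2(P)$ be the number of $2$-faces of $P$.
    Summing over all corners and using Lemma~\ref{lem:polygon},
    Proposition~\ref{prop:vertex} and \eqref{eq:exterior}, we obtain
    \[
        f_2(P) \ \leq \ \sum_{(v, F)} \alpha(v, F) \ < \
        \sum_{(v, F)} \eps(v, F) \ = \ f_2(P)\,,
    \]
    which is absurd.
\end{proof}

The constants $a$ and $b$ balance two kinds of vertices: simple vertices, and
cusps with several components of $17$ nodes. If $P$ is simple, then only the case
$r = 1$ occurs, and the same proof with $a = \frac15$ and $b = \frac25$ gives
$n \leq 70$. A finer analysis of triangles and quadrilaterals should lower both
numbers further, but we do not see how to reach $21$ in this way.

\end{document}
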